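# Fourier's law for anharmonic crystals with self-consistent reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fourier's law for the steady state of the anharmonic chain with self-consistent reservoirs, in the setting of Bonetto, Lebowitz, Lukkarinen and Olla. There is no smallness assumption on the anharmonicity, the coupling or the temperature difference, and the potentials may be non-convex. Every self-consistent profile converges to the solution of the nonlinear stationary heat equation, and the conductivity is given by the Green–Kubo formula. The same holds in every dimension for convex potentials or weak coupling. For weak coupling we also prove that the profile is unique.

## 1. The problem and the results

### The model

Let $\Lambda=\{1,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$, $N\ge3$, with graph distance $|x-y|$. Site $x$ carries $z_x=(q_x,p_x)\in\mathbb R^2$, and $q_y=0$ on the walls $y_1\in\{0,N+1\}$. Put

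$$\mathcal E_x=\tfrac12p_x^2+W(q_x)+\tfrac12\sum_{y\sim x}V(q_x-q_y),\qquad \sum_x\mathcal E_x=\tfrac12|p|^2+U(q).$$

As in [BLLO], $V$ and $W$ are smooth and even, with

$$W''(s)\to a>0,\qquad V''(s)\to b>0\qquad(|s|\to\infty).$$

We normalise $V(0)=W(0)=0$. Given $\gamma>0$ and a *profile* of temperatures $T_x>0$, the dynamics is

$$dq_x=p_x\,dt,\qquad dp_x=-(\partial_{q_x}U+\gamma p_x)\,dt+\sqrt{2\gamma T_x}\,d\beta_x,$$

with independent Brownian motions $\beta_x$. Its generator is $L=L_T=\mathcal A+\mathcal S$, where

$$\mathcal A=p\cdot\nabla_q-\nabla U\cdot\nabla_p,\qquad \mathcal S=\gamma\sum_x(T_x\partial_{p_x}^2-p_x\partial_{p_x}).$$

The semigroup $P_t$ has a unique invariant probability $\mu_T$, which has a smooth density [MSH; BLLO, §2]. For a constant profile $\theta$ it is the Gibbs measure $\mu_\theta$.

The energy current $j_{x,y}=-\frac12(p_x+p_y)V'(q_y-q_x)$ satisfies

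$$\mathcal A\mathcal E_x=\sum_{y\in\Lambda,\ y\sim x}j_{y,x},\qquad \mathcal S\mathcal E_x=\gamma(T_x-p_x^2).\tag{1.1}$$

For $x_1<N$ write $x^+=x+e_1$ and $j_x=j_{x,x^+}$.

A profile is *layered* if it depends only on $i=x_1$. We then write $T_i$, $(\nabla T)_i=T_i-T_{i+1}$ and $\|i\|=\min(i,N-i)$. A layered profile is *self-consistent* if $T_1=T_L$, $T_N=T_R$, and $\mu_T(p_x^2)=T_x$ for $1<x_1<N$. By (1.1), the last condition says exactly that $J=\mu_T(j_x)$ does not depend on $x$.

### Previous results

The model goes back to Bolsterli, Rich and Visscher [BRV]. Bonetto, Lebowitz and Lukkarinen [BLL] proved Fourier's law for harmonic potentials.

The best anharmonic results I know are those of [BLLO]. They prove:

- existence of a self-consistent profile, assuming uniqueness of the steady state when some temperatures vanish;
- local uniqueness when $T_L-T_R$ is small, depending on $N$;
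- upper bounds on the linear-response conductivity $\kappa_N^{\rm sc}$ and on the Green–Kubo conductivity $\kappa$;
- $J=O(1/N)$, assuming that the profile is bounded uniformly in $N$.

They leave boundedness and uniqueness open and conjecture that $\kappa_N^{\rm sc}\to\kappa$. Fourier's law itself had been obtained only by a perturbative computation [PF].

For related models, there are results on harmonic chains with conservative noise (see [KOS]), on the Green–Kubo integral with velocity flips [BO], and on closure approximations [BK]. Functional inequalities are known when the anharmonicity vanishes as $N\to\infty$ [Lu]. None of these gives Fourier's law for the steady state of an anharmonic lattice.

### New results

Fix $0<T_-\le T_+$ and put $\theta_0=\min(1,T_-/2)$. Assume **one** of the following:

- **(a)** $d=1$, with no further condition;
- **(b)** $V''\ge0$ and $W''>0$;
- **(c)** $\|V''\|_\infty\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(W,\gamma,d,T_\pm)>0$ is fixed after Lemma 4.

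**Theorem 1.** For $\theta\ge\theta_0$, the equilibrium correlation $\mu_\theta(j_{x+y}P_tj_x)$ has a limit $C_\theta(y,t)$ as $\|x_1\|\to\infty$. The Green–Kubo conductivity

$$\kappa(\theta)=\theta^{-2}\sum_{y\in\mathbb Z^d}\int_0^\infty C_\theta(y,t)\,dt$$

converges absolutely, and is continuous and strictly positive.

There is $N_0$ such that a self-consistent profile exists whenever $N\ge N_0$ and $T_-\le T_R\le T_L\le T_+$. **Every** such profile satisfies the following, uniformly in $T_L,T_R$ and the profile.

1. *Bounds.* $|T_i-T_{i+1}|\le C(T_L-T_R)/N$ and $T_R-C/N\le T_i\le T_L+C/N$.
2. *Fourier's law.* As $\|i\|\to\infty$, $\kappa(T_i)(T_i-T_{i+1})=(1+o(1))J$. As $N\to\infty$,
$$NJ=(1+o(1))\int_{T_R}^{T_L}\kappa(\theta)\,d\theta .$$
3. *Profile.* $\max_i|T_i-\Theta(i/N)|\to0$, where $\int_{\Theta(s)}^{T_L}\kappa=s\int_{T_R}^{T_L}\kappa$. Thus $(\kappa(\Theta)\Theta')'=0$.
4. *Local equilibrium.* Let $f$ be a fixed smooth function of the sites within a fixed distance of $x$, with $f$ and $\nabla f$ polynomially bounded. Then $|\mu_T(f)-\mu_{\theta}(f)|\le C_f/N$, where $\theta=T_x$.

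Letting $T_L-T_R\to0$ first in item 2 proves the conjecture $\kappa_N^{\rm sc}\to\kappa$.

**Theorem 2.** In case (c), the self-consistent profile is unique for all large $N$.

I do not prove exact uniqueness in cases (a) and (b). Potentials with superquadratic growth, and the purely Hamiltonian bulk, are outside the scope of this paper.

### Method

The starting point is the idea of Guillin, Le Bris and Monmarché [GLM], which builds on [EGZ]. They couple two kinetic systems and weight each particle's discrepancy by a Lyapunov function that includes an *average over the other particles*. The average absorbs the interaction. This gives estimates uniform in time and system size, and hence a comparison with a simpler reference dynamics.

Here the mean-field average becomes an exponentially localised one, and the reference dynamics is equilibrium at the local temperature. In case (c) their reflection–synchronous coupling then gives a contraction. In cases (a) and (b) we keep the weights but obtain the decay from entropy. A comparison formula turns self-consistency into a linear equation for $\nabla T$ with a superlinear error, which we analyse in Section 6.

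## 2. Weights and elementary couplings

**Scaling.** The substitution $z=\sqrt\theta\,\tilde z$ divides temperatures and currents by $\theta$. It replaces $V$ by $V_\theta(s)=\theta^{-1}V(\sqrt\theta s)$, and likewise $W$. Put $V_\infty=bs^2/2$ and $W_\infty=as^2/2$.

Convolving $V,W$ with a wide even mollifier and then rescaling gives, for $\theta\in[\theta_0,\infty]$,

$$V_\theta=V^c+V^b,\quad W_\theta=W^c+W^b,\qquad \tfrac b2\le (V^c)''\le2b,\quad \tfrac a2\le (W^c)''\le 2a.\tag{2.1}$$

Here $V^b,W^b$ and their first two derivatives are bounded uniformly in $\theta$.

In Sections 2–5 the potentials are any of these rescaled pairs; $\theta=1$ is the original pair. **Constants $c,C>0$ are independent of $\theta$, $N$ and the sites.** They may depend on a bound $B$ for the temperatures and on the exponents $\alpha,k$ below.

For a ball $\Delta\subset\Lambda$, the *system in $\Delta$* has Hamiltonian $\sum_{x\in\Delta}\mathcal E_x$, with $z=0$ off $\Delta$.

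**Weights.** For a site $x$ and $\alpha>0$, put $w_y=e^{-\alpha|x-y|}$ and

$$r_x(z,z')=\sum_yw_y|z_y-z_y'|,\qquad G_x(z)=G_{x,\alpha}(z)=\Big(1+\sum_yw_y|z_y|^2\Big)^{1/2}.$$

For $f\in C^1$, let $[f]=[f]_{x,\alpha,k}$ be the least $A$ such that $|f|\le AG_x^k$ and $|\nabla_{z_y}f|\le Aw_yG_x^k$ for all $y$. Since $G_x$ is convex,

$$|f(z)-f(z')|\le[f]\;r_x(z,z')\,\big(G_x(z)+G_x(z')\big)^k.\tag{2.2}$$

Note that $|z_y|\le w_y^{-1/2}G_x$ and $[j_x]_{x,\alpha,2}\le C$.

**Lemma 1.** There is $\alpha_0>0$ such that, for $\alpha\le\alpha_0$, $T\le B$ and any ball, there are functions $\mathcal H_x\asymp G_x^2$ with

$$L\mathcal H_x^k\le-ck\,\mathcal H_x^k+C_k\qquad(k=1,2,\dots),$$

where $c$ does not depend on $k$. Hence $P_tG_x^k\le C_kG_x^k$ and $\mu_T(G_x^k)\le C_k$.

If $\|V''\|_\infty$ is small enough, depending on $W,\gamma,d,\theta_0$, this also holds for $\alpha=1$, with constants independent of $V$.

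*Proof.* Take $\mathcal H_x=\sum_yw_y(\mathcal E_y+\frac\gamma2p_yq_y+\frac{\gamma^2}4q_y^2+C_0)$ with $C_0$ large. Then

$$L\mathcal H_x=\sum_yw_y\Big(\gamma T_y-\tfrac\gamma2p_y^2-\tfrac\gamma2q_y\partial_{q_y}U+\sum_{v\sim y}j_{v,y}\Big).$$

Group the interaction terms by bonds. Use $sW'(s)\ge as^2/4-C$, $sV'(s)\ge-C$, $j_{v,y}=-j_{y,v}$, and $|w_y-w_v|\le C\alpha w_y$ for neighbours. For small $\alpha$ this gives $L\mathcal H_x\le-c\mathcal H_x+C$. The bound for powers follows from $|\nabla_p\mathcal H_x|^2\le C\mathcal H_x$.

For the last assertion, the terms containing $V$ are $O(\|V''\|_\infty G_x^2)$ and can be absorbed. ∎

**Lemma 2 (synchronous coupling).** Let $Z,Z'$ start from $z,z'$, with profiles $T,T'\le B$. Let $Z^\Delta$ be the system with profile $T$ in the ball of radius $\ell$ about $x$, started from the restriction $z_\Delta$. If all three use the same noise, then

$$r_x(Z_t,Z_t')\le e^{Ct}\Big(r_x(z,z')+C\sum_yw_y|T_y-T'_y|^{1/2}\sup_{s\le t}|\beta_y(s)|\Big),\tag{2.3}$$

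$$\|r_x(Z_t,Z^\Delta_t)\|_{L^2}\le Ce^{Ct-\alpha\ell/4}G_x(z).\tag{2.4}$$

*Proof.* The drift is Lipschitz for $r_x$, so (2.3) follows from Gronwall's lemma. For (2.4), the two equations agree at sites with $|y-x|<\ell$. The other sites contribute at most $Ce^{-\alpha\ell/4}(G_x(Z_t)+G_x(Z_t^\Delta))$ to $r_x$. Apply Lemma 1 and Gronwall's lemma. ∎

The next lemma uses the coupling by change of measure of [GW].

**Lemma 3.** Let $1/B\le T\le B$. In any ball, the relative entropy satisfies

$$\mathrm{Ent}(\delta_zP_1\,|\,\delta_{z'}P_1)\le C|z-z'|^2.\tag{2.5}$$

Moreover, for smooth $v$,

$$|v|+|Lv|\le AG_x^k\quad\Longrightarrow\quad|\nabla_pv|\le CAG_x^k,\tag{2.6}$$

and $|g|\le AG_x^k$ implies $|\nabla P_1g|\le CAG_x^k$.

*Proof.* Let $t\le1$ and $h=(h_q,h_p)$. Let $\zeta$ be the cubic path with $(\zeta,\dot\zeta)(0)=h$ and $(\zeta,\dot\zeta)(t)=0$. The process $Z+(\zeta,\dot\zeta)$ starts from $z+h$ and equals $Z_t$ at time $t$. It solves the equation with the extra force

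$$\ddot\zeta+\gamma\dot\zeta+\nabla U(q+\zeta)-\nabla U(q).$$

The squared $L^2(0,t)$ norm of this force is at most $CI$, where $I=t^{-3}|h_q|^2+t^{-1}|h_p|^2$.

By Girsanov's theorem, $P_tg(z+h)=\mathbb E[Rg(Z_t)]$ with $\mathbb ER=1$ and $\mathbb ER^2\le e^{CI}$. This gives (2.5). By Cauchy–Schwarz, the local Lipschitz constant of $P_tg$ is at most $Ct^{-3/2}(P_tg^2)^{1/2}$. In the $p$ variables it is at most $Ct^{-1/2}(P_tg^2)^{1/2}$. With Lemma 1, the first bound gives the last claim. The second, applied to $v=P_1v-\int_0^1P_tLv\,dt$, gives (2.6). ∎

## 3. Relaxation at a rate independent of the volume

Call a profile *mixing* if, in every ball $\Delta$, the Euclidean Wasserstein distance satisfies

$$\mathcal W_1(\delta_zP_t^\Delta,\delta_{z'}P_t^\Delta)\le Ce^{-ct}\big(|\Delta|+|z|+|z'|\big)^C.\tag{M}$$

### Weak coupling

**Lemma 4.** For each $B\ge1$ there is $\varepsilon_0(W,\gamma,d,\theta_0,B)>0$ such that, if $\|V''\|_\infty\le\varepsilon_0$, every profile with values in $[1/B,B]$ is mixing.

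In (c) we take this $\varepsilon_0$ with $B=\max(1/\theta_0,2T_+)$.

*Proof.* Let $\varepsilon=\|V''\|_\infty\le1$ be small enough for the last part of Lemma 1. For two copies of the system put

$$X_y=q_y-q'_y,\qquad Y_y=X_y+\gamma^{-1}(p_y-p'_y),\qquad s_y=\lambda|X_y|+|Y_y|,$$

where $\lambda=2\gamma^{-2}(\|W''\|_\infty+2d)$.

*The coupling.* Fix $\xi>0$. Take $\chi:\mathbb R\to[0,1]$ with $\chi$ and $\sqrt{1-\chi^2}$ Lipschitz, $\chi=0$ on $[-\xi/2,\xi/2]$, and $\chi=1$ off $[-\xi,\xi]$. Drive site $y$ of the two copies by

$$\pm\chi(Y_y)\,d\beta_y+\sqrt{1-\chi(Y_y)^2}\,d\tilde\beta_y,$$

with $\tilde\beta$ an independent copy of $\beta$. By Lévy's characterisation this is a coupling. The noise in $Y_y$ vanishes near $0$, so $|Y_y|$ has no local time term. With $\Gamma=(\lambda+\frac12)\gamma$ we get

$$ds_y\le\Big(\Gamma|Y_y|-\tfrac\gamma2s_y+\tfrac\varepsilon\gamma\sum_{v\sim y}|X_v|\Big)dt+\sqrt{8T_y/\gamma}\;\chi\,\mathrm{sgn}(Y_y)\,d\beta_y .$$

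*The semimetric.* Use $\mathcal H_y$ with $\alpha=1$, and put $\Gamma'=4(\Gamma+2)$. Choose $k$ so large that $Q_y=\mathcal H_y^k(z)+\mathcal H_y^k(z')$ has drift at most $C_2-\Gamma'Q_y$. Define

$$\rho=\sum_{y\in\Delta}F(s_y)\,\mathcal G_y,\qquad \mathcal G_y=1+\eta Q_y,$$

with $\eta>0$ and a concave $F$, $0<F'\le1$, chosen below.

Since $|\partial_{p_y}\mathcal H_y^k|\le C\mathcal H_y^k$, the covariation rate of $F(s_y)$ and $\mathcal G_y$ is at most $C_1\chi^2F'\mathcal G_y$. Here $C_1$ does not depend on $\eta$ or $F$. So the drift of $F(s_y)\mathcal G_y$ is at most

$$\mathcal G_y\Big[F'\cdot\big(\Gamma|Y_y|-\tfrac\gamma2s_y\big)+\chi^2\big(\tfrac{4T_y}\gamma F''+C_1F'\big)\Big]+\eta F\cdot(C_2-\Gamma'Q_y)+\tfrac\varepsilon\gamma\mathcal G_y\sum_{v\sim y}|X_v|.\tag{3.1}$$

Note that $Q_y\ge cs_y^{2k}$. Choose, in this order:

- $\nu$ with $4\nu(1+2s)/(\gamma B)\ge C_1+\Gamma s$ for all $s\ge0$;
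- $R_1$ such that $s_y\ge R_1$ implies $\Gamma'Q_y\ge2C_2$;
- $\eta=\gamma e^{-\nu(R_1+R_1^2)}/(4C_2)$;
- $R_2\ge\max(R_1,C_1)$ such that $s_y\ge R_2$ implies $\eta Q_y\ge1$.

Let $F(0)=0$ and $F'(s)=e^{-\nu(\bar s+\bar s^2)}$, where $\bar s=\min(s,R_2)$. Then $F'$ is Lipschitz, which suffices for Itô's formula, and $sF'(s)\le F(s)\le s$.

*Contraction.* Since $|Y_y|\le\xi+\chi^2s_y$, the bracket in (3.1) is at most $\Gamma\xi-\frac\gamma2s_yF'(s_y)$ when $s_y\le R_2$. There are three regions.

- If $s_y\le R_1$, the second term of (3.1) is at most $\frac\gamma4s_yF'(s_y)$.
- If $R_1<s_y\le R_2$, the second term is nonpositive.
- If $s_y>R_2$, the bracket is at most $(\Gamma+1)F$ and the second term is at most $-(\Gamma+2)F\mathcal G_y$.

In each region the first two terms sum to at most $\Gamma\xi\mathcal G_y-cF(s_y)\mathcal G_y$.

Because the weights are spatial averages, $\mathcal G_y\le C\mathcal G_v$ for $v\sim y$. The last term of (3.1) is therefore at most $C\varepsilon\sum_{v\sim y}F(s_v)\mathcal G_v$. Summing over $y$,

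$$\tfrac d{dt}\mathbb E\rho\le-(c-C\varepsilon)\mathbb E\rho+\Gamma\xi\sum_y\mathbb E\mathcal G_y .$$

Take $\varepsilon$ small, integrate, and let $\xi\to0$. Since $c|z-z'|\le\rho\le C(|\Delta|+|z|+|z'|)^C$, (M) follows. ∎

### Cases (a) and (b)

Say that $\pi$ satisfies LSI($\varrho$) if $\mathrm{Ent}(h\pi|\pi)\le\frac1{2\varrho}\int|\nabla h|^2h^{-1}d\pi$ for all probability densities $h$. We use the Bakry–Émery and Holley–Stroock criteria, tensorisation, and Talagrand's inequality [BGL]. We also use three further results.

**(F1)** [OR, Theorem 1]. Suppose the one-site conditional laws of $\pi\propto e^{-H}$ satisfy LSI($\varrho$), and $\sum_{l\ne i}\|\partial_i\partial_lH\|_\infty\le\varrho/2$ for all $i$. Then $\pi$ satisfies LSI($\varrho/2$).

**(F2)** [OR, Theorem 2]. Split the variables into two groups. Suppose the marginal of the first group and all conditional laws of the second satisfy LSI($\varrho$). Suppose the mixed Hessian of $H$ has operator norm at most $A$. Then $\pi$ satisfies an LSI with constant depending only on $\varrho$ and $A$.

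**(F3)** [Mo, Theorem 10], as applied in [GM, proof of Theorem 1]. Consider Langevin dynamics at temperature 1. Suppose $U$ has bounded derivatives of every order $\ge2$, $\|\nabla^2U\|\le A$, and the Gibbs measure $\mu$ satisfies LSI($\varrho$). Then $\mathrm{Ent}(\nu P_t|\mu)\le Ce^{-ct}\mathrm{Ent}(\nu|\mu)$, with $c,C$ depending only on $A,\varrho,\gamma$.

**Lemma 5.** In cases (a) and (b), the profile $T\equiv1$ is mixing.

*Proof.* Suppose first that $\pi\propto e^{-U}$ satisfies an LSI uniformly over balls. For $t\ge1$, Talagrand's inequality, (F3), convexity of relative entropy and (2.5) give

$$\mathcal W_2^2(\delta_zP_t,\mu)\le Ce^{-ct}\int|z-z'|^2\,\mu(dz').$$

Bounded higher derivatives are not needed for this conclusion. Indeed, even mollification preserves the Hessian bound and approximates $U$ and $\nabla U$ uniformly, so we can use Holley–Stroock and pass to the limit. Lemma 1 bounds the integral by $C(|z|^2+|\Delta|)$ and also covers $t\le1$. This proves (M).

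In case (b), the uniform LSI follows from Bakry–Émery. For $d=1$ we prove it in three steps. Let $\pi'$ denote $\pi$ conditioned on arbitrary values at an arbitrary set of sites.

*Step 1: one-site marginals.* Write $U=U^c+U^b$ as in (2.1), and let $\bar\pi'$ be the analogue of $\pi'$ for $U^c$. The matrix $\nabla^2U^c$ has nonpositive off-diagonal entries and row sums at least $a/2$. Run the overdamped Langevin diffusions for $\pi'$ and $\bar\pi'$ with the same noise. The maximum principle gives

$$\tfrac d{dt}\|q-\bar q\|_\infty\le-\tfrac a2\|q-\bar q\|_\infty+C.$$

Letting $t\to\infty$ yields a coupling of $\pi'$ and $\bar\pi'$ with $\|q-\bar q\|_\infty\le C$.

Let $e^{-h}$ and $e^{-\bar h}$ be their marginal densities at a site $y$. By Prékopa's theorem, $\bar h''\ge a/2$. The coupling therefore bounds the centred moments of $q_y$ under $\pi'$ uniformly.

Next, $h'(s)=\pi'(\partial_{q_y}U\mid q_y=s)$, and similarly for $\bar h$. The coupling with $q_y=s$ also fixed gives $|h'-\bar h'|\le C$. Mollifying $h-\bar h$ on a large scale writes $h$ as an $a/4$-convex function plus a uniformly bounded one. So all these marginals satisfy LSI($\varrho$), for a single $\varrho>0$.

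*Step 2: covariances.* Suppose the free sites of $\pi'$ are $1,\dots,n$, and $f,g$ are 1-Lipschitz. We claim that $|\mathrm{Cov}(f(q_1),g(q_n))|\le\eta_n$, where $\eta_n\to0$ uniformly in the conditioning. We use a swapping argument (cf. [Sh]).

Take independent copies $q,q'$ and condition on the unordered pairs $\{q_y,q'_y\}$. The signs of $q_y-q'_y$ then form an Ising chain with zero field and free ends. Its couplings satisfy $|I_y|\le C|q_y-q_y'||q_{y+1}-q'_{y+1}|$. Hence

$$2|\mathrm{Cov}(f(q_1),g(q_n))|\le\mathbb E\Big[|q_1-q_1'|\,|q_n-q_n'|\prod_{y<n}\tanh|I_y|\Big].$$

Let $\bar I$ be the average of the $|I_y|$. By Step 1, $\mathbb E\bar I\le C$. By concavity of $\log\tanh$, the product is at most $(\tanh\bar I)^{n-1}$. Its second moment is thus at most $(\tanh R)^{2n-2}+C/R$ for every $R$. Cauchy–Schwarz and Step 1 prove the claim.

*Step 3: two scales.* Mark every $(n+1)$-th site. Given the marked variables, $\pi$ is a product over blocks of at most $n$ sites. It satisfies an LSI with constant depending only on $n$, by (2.1) and Holley–Stroock.

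The marginal of the marked variables has one-site conditional laws satisfying LSI($\varrho$), by Step 1. The mixed derivatives of its potential vanish except for consecutive marked sites. There they are, up to sign, covariances of $V'$ at the two ends of a block, so they are at most $C\eta_n$. Fix $n$ large and apply (F1), then (F2). ∎

Thus $T\equiv1$ is mixing in all three cases, uniformly in $\theta\in[\theta_0,\infty]$.

## 4. The Poisson equation and comparison of steady states

**Proposition 6.** Let $T$ be mixing, with values in $[1/B,B]$, and let $[f]_{x,\alpha,k}\le1$ with $\alpha\le\alpha_0$. There are $\alpha',k'$ such that

$$[P_tf-\mu_Tf]_{x,\alpha',k'}\le Ce^{-ct}.\tag{4.1}$$

If $f$ is smooth, then $u=\int_0^\infty(P_tf-\mu_Tf)\,dt$ is smooth, $-Lu=f-\mu_Tf$, and

$$[u]_{x,\alpha',k'}\le C,\qquad|\partial^2_{p_y}u|\le Ce^{-\alpha'|x-y|}G_{x,\alpha'}^{k'}.\tag{4.2}$$

If $f=j_x$, the last bound also holds for $\partial_{p_y}^3u$.

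*Proof.* Let $\Delta$ be the ball about $x$ of radius $\ell=\lceil C't\rceil$. Take $C'$ so large that the right side of (2.4) is at most $Ce^{-t}G_x(z)$.

We have $|z_\Delta|\le e^{\alpha_1\ell/2}G_{x,\alpha_1}(z)$. Choose $\alpha_1\le\alpha$ so small that this growth uses at most half of the rate in (M), and write $G=G_{x,\alpha_1}$. By (2.4), (M) and the triangle inequality, there is a coupling of $\delta_zP_t$ and $\delta_{z'}P_t$ with

$$\mathbb E\,r_x\le Ce^{-ct}(G(z)+G(z'))^C.$$

Use (2.2), the bound $r_x(z,z')\le C(G(z)+G(z'))$, Cauchy–Schwarz and Lemma 1. Integrating $z'$ against $\mu_T$ gives

$$|P_tf-\mu_Tf|\le Ce^{-ct}G^{k'}.$$

For $t\ge1$, the last claim of Lemma 3 then gives $|\nabla P_tf|\le Ce^{-ct}G^{k'}$. For all $t$, (2.2) and (2.3) give $|\nabla_{z_y}P_tf|\le Ce^{Ct-\alpha|x-y|}G^{k'}$. A geometric mean, with small weight on the second bound, proves (4.1).

Integrating in time bounds $[u]$. The equation for $u$ holds in distributions, so $u$ is smooth by Hörmander's theorem. Differentiating it,

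$$\begin{aligned}
L\partial_{p_y}u&=-\partial_{p_y}f-\partial_{q_y}u+\gamma\partial_{p_y}u,\\
L\partial_{q_y}u&=-\partial_{q_y}f+\textstyle\sum_v(\partial_{q_y}\partial_{q_v}U)\,\partial_{p_v}u,\\
L\partial^2_{p_y}u&=-\partial^2_{p_y}f-2\partial_{p_y}\partial_{q_y}u+2\gamma\partial^2_{p_y}u .
\end{aligned}$$

By (2.6), the first two identities bound $\partial_{p_y}^2u$ and $\partial_{p_y}\partial_{q_y}u$ as in (4.2). Since $\partial_{p_y}^2j_x=0$, the third then bounds $\partial^3_{p_y}u$ when $f=j_x$. ∎

Write $u_x$ for the solution with $f=j_x$. In the next statement, $T'$ need not be mixing and needs no uniform lower bound.

**Corollary 7.** In the same setting, let $f$ be smooth and let $0<T'\le B$ be any profile. Put $\omega_x=\sum_ye^{-c|x-y|}|T'_y-T_y|$, with $c$ small enough. Then

$$\mu_{T'}f-\mu_Tf=\gamma\sum_y(T'_y-T_y)\,\mu_{T'}(\partial^2_{p_y}u),\qquad|\mu_{T'}f-\mu_Tf|\le C\omega_x,\tag{4.3}$$

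$$|\mu_{T'}(\partial^2_{p_y}u_x)-\mu_T(\partial^2_{p_y}u_x)|\le Ce^{-c|x-y|}\omega_x^{1/4}.\tag{4.4}$$

*Proof.* The functions $u$ and $L_{T'}u=L_Tu+\gamma\sum_y(T_y'-T_y)\partial_{p_y}^2u$ grow polynomially. So $\mu_{T'}(L_{T'}u)=0$, which is the identity in (4.3). The bound follows from (4.2) and Lemma 1.

Let $v_h$ be the centred second difference quotient of $u_x$ in $p_y$, with step $h\le1$. Then $|v_h-\partial_{p_y}^2u_x|\le ChG_{x,\alpha'}^{k'}$ and $[v_h]_{x,\alpha',k'}\le Ch^{-2}$. Applying (4.3) to $v_h$ bounds the left side of (4.4) by $C(h+h^{-2}\omega_x)$, hence by $C\omega_x^{1/3}$. By (4.2) it is also at most $Ce^{-\alpha'|x-y|}$. Take a geometric mean. ∎

## 5. The conductivity matrix

### A test function

For any profile, put

$$\partial_v^*=p_v-T_v\partial_{p_v},\qquad D_v=T_v\partial_{q_v}-\partial_{q_v}U.$$

For $\psi=\psi(q)$, direct computation gives

$$\mathcal A(p_y\psi)=D_y\psi+\sum_v\partial_v^*(p_y\partial_{q_v}\psi),\qquad\mathcal S(p_y\psi)=-\gamma\,\partial_y^*\psi.\tag{5.1}$$

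Fix a nonzero $\varphi\in C_c^\infty(\mathbb R)$, $\varphi\ge0$, supported where $V_\theta''\ge b/2$ for all $\theta\ge\theta_0$. Set

$$\phi_x=\varphi(q_{x^+}-q_x),\qquad V''_x=V''(q_{x^+}-q_x),\qquad\Phi_x=p_xD_{x^+}\phi_x-p_{x^+}D_x\phi_x .$$

Since $[D_x,D_{x^+}]=(T_x-T_{x^+})V_x''$, (5.1) gives

$$(\pm\mathcal A+\mathcal S)\Phi_x=\pm(T_x-T_{x^+})V_x''\phi_x+\sum_{|v-x|\le2}\partial_v^*\Psi^\pm_{x,v},\qquad|\Psi_{x,v}^\pm|\le CG_x^2.\tag{5.2}$$

### Linear response

In the rest of this section $T\equiv1$, $\mu$ is the Gibbs measure, and $L^*=-\mathcal A+\mathcal S$ is the adjoint in $L^2(\mu)$. The bounds (4.2) justify all integrations by parts. For any $x$ with $x_1=i$, define

$$K_{il}=K_{il}(\theta)=\sum_{y:\,y_1=l}\mu(j_yu_x),\qquad1\le i,l\le N-1 .$$

**Proposition 8.** Uniformly in $\theta\in[\theta_0,\infty]$:

1. For a layered profile $0<\tau\le B$ and $x_1=i$,
$$|\mu_\tau(j_x)-(K\nabla\tau)_i|\le C\Big(\sum_le^{-c|i-l|}|\tau_l-1|\Big)^{5/4}.$$
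2. $g\cdot Kg\ge c|g|^2$ for all $g$, and $|K_{il}|+|(K^{-1})_{il}|\le Ce^{-c|i-l|}$.
3. $\kappa(\theta)$ exists, lies in $[c,C]$, and is continuous on $[\theta_0,\infty)$. The vector $m(\theta)=K^{-1}\mathbf 1$ satisfies $m_i(\theta)\to1/\kappa(\theta)$ as $\|i\|\to\infty$.

Here $\kappa(\infty)$ means the conductivity of the harmonic pair. In particular $|m_i|\le C$, and there is $n_0$ with $m_i\ge c$ whenever $\|i\|\ge n_0$.

*Proof.* **Item 1.** For $1\le l\le N$, put

$$A_{il}=\gamma\sum_{y_1=l}\mu(\partial^2_{p_y}u_x)=\gamma\sum_{y_1=l}\mu\big((p_y^2-1)u_x\big).$$

By parity in $p$, $\mu(u_xL^*\mathcal E_y)=-\mu(j_x\mathcal E_y)=0$. Sum over layer $l$ and use (1.1). This gives $A_{il}=K_{il}-K_{i,l-1}$, with $K_{i0}=K_{iN}=0$. Thus

$$Ah=K\nabla h\qquad(h\in\mathbb R^N).\tag{5.3}$$

Item 1 now follows from (4.3) and (4.4).

**Item 2.** Gaussian integration by parts gives

$$\mu(j_yf)=-\tfrac12\mu\big(V'(q_{y^+}-q_y)(\partial_{p_y}+\partial_{p_{y^+}})f\big).\tag{5.4}$$

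With (4.1) this yields

$$|\mu(j_yP_tj_x)|\le Ce^{-ct-c|x-y|},\tag{5.5}$$

and hence the decay of $K$.

Take $f=\Phi_x$ in (5.4) and use $\mu(\psi D_v\phi_x)=-\mu(\phi_x\partial_{q_v}\psi)$. A nonzero term requires both $x$ and $x^+$ to lie in $\{y,y^+\}$. We obtain

$$\mu(j_y\Phi_x)=\mathbf 1_{y=x}\,\mu(V_x''\phi_x).$$

Moreover $\mu(V''_x\phi_x)\ge c$. Indeed, by Lemma 1, the positions at the neighbours of $x^+$ are bounded by some $C$ with probability at least $1/2$. On that event, the conditional density of $q_{x^+}$ is uniformly bounded below on compact sets.

Let $u=\sum_xg_{x_1}u_x$. Then $g_{x_1}\mu(V_x''\phi_x)=-\mu(uL^*\Phi_x)$. By (5.2) with $T\equiv1$,

$$c|g_{x_1}|\le\sum_{|v-x|\le2}\|\partial_{p_v}u\|_{L^2(\mu)}.$$

Square and sum over $x$:

$$cN^{d-1}|g|^2\le\gamma\sum_v\|\partial_{p_v}u\|^2_{L^2(\mu)}=-\mu(uLu)=N^{d-1}g\cdot Kg .$$

For the inverse we use the Combes–Thomas argument. By Schur's test, conjugating $K$ by $\mathrm{diag}(e^{\pm\epsilon l})$ changes it by $O(\epsilon)$ in operator norm. For small $\epsilon$ the conjugates therefore have uniformly bounded inverses. This gives the decay of $K^{-1}$.

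**Item 3.** Fix $y-x$ and $t$. Apply (4.1) to $j_yP_tj_x$, at time $s$ and initial point $0$, and then apply (2.4):

$$\mu(j_yP_tj_x)=\mathbb E_0\big[j_y(Z^\Delta_s)j_x(Z^\Delta_{s+t})\big]+O\big(e^{-cs}+e^{C(s+t)-c\ell}\big).$$

Here $\Delta$ is the ball of radius $\ell$ about $x$. If $\|x_1\|>\ell+1$, the expectation does not depend on $N$ or $x$, and it is continuous in $\theta$. Choosing $s$ and then $\ell$ large shows that the correlation converges, uniformly in $\theta$, to a continuous limit. By scaling, this limit is $\theta^{-2}C_\theta(y-x,t)$.

By (5.5), $\kappa$ is bounded and continuous, and $(K\mathbf 1)_i\to\kappa$ as $\|i\|\to\infty$. Item 2 with $g=\mathbf 1$ gives $\kappa\ge c$. Finally, use $\kappa m-\mathbf 1=K^{-1}(\kappa\mathbf 1-K\mathbf 1)$ and the decay of $K^{-1}$. ∎

## 6. Proof of Theorem 1

The claims about $\kappa$ were proved in Proposition 8. We return to the original variables. Let $T$ be any self-consistent profile, and put

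$$g=\nabla T,\qquad M=\max_iT_i,\qquad\epsilon=(\|g\|_\infty/M)^{1/4}.$$

Nothing is known yet about $M$ or $\min_iT_i$.

### Step 1. Entropy production

This step follows [BLLO]. Let $\varrho$ be the density of $\mu_T$. For $\eta\in C_c^\infty(0,\infty)$ with $0\le\eta\le1$, define $\Xi$ by $\Xi''(s)=\eta(s)/s$ and $\Xi(0)=\Xi'(0)=0$. With $L^\dagger$ the Lebesgue adjoint,

$$L^\dagger\Xi(\varrho)=\gamma\sum_xT_x\Xi''(\varrho)(\partial_{p_x}\varrho)^2-\gamma|\Lambda|\big(\varrho\,\Xi'(\varrho)-\Xi(\varrho)\big).$$

Here $\Xi(\varrho)\in L^1$ and $0\le s\Xi'(s)-\Xi(s)\le s$. Integrate against a cutoff at radius $R$. The drift grows linearly, so the left side tends to $0$ as $R\to\infty$. Letting $\eta\uparrow1$ gives $\sum_xT_x\int(\partial_{p_x}\varrho)^2/\varrho\le|\Lambda|$.

For $x_1=i$, set

$$\sigma_i=\frac1{T_i}\int\frac{(T_i\partial_{p_x}\varrho+p_x\varrho)^2}{\varrho}.$$

By (1.1), $J=\gamma(T_L-\mu_Tp_x^2)$ on the first layer and $J=\gamma(\mu_Tp_x^2-T_R)$ on the last. Expanding the square gives the first inequality below, and Cauchy–Schwarz gives the second:

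$$\sum_i\sigma_i\le\frac J\gamma\Big(\frac1{T_R}-\frac1{T_L}\Big),\qquad|\mu_T(\partial_x^*\Psi)|\le\sqrt{T_i\sigma_i}\,\|\Psi\|_{L^2(\mu_T)}.\tag{6.1}$$

Since $j_x=-\frac12(\partial_x^*+\partial_{x^+}^*)V'(q_{x^+}-q_x)$, Lemma 1 gives $J^2\le C_M(\sigma_i+\sigma_{i+1})$. Summing over $i$, and using the formula for $J$ on the first layer,

$$0\le J\le\gamma T_+,\qquad J\le C_M(T_L-T_R)/N.\tag{6.2}$$

### Step 2. The profile can hardly rise

Suppose $T_i\ge\max(\theta_0,M/B)$. Rescale by $\theta=T_i$, apply item 1 of Proposition 8 at every bond, and multiply by $K^{-1}$. Jensen's inequality gives

$$|g_i-Jm_i(T_i)|\le C_BT_i^{-1/4}\sum_le^{-c|i-l|}|T_l-T_i|^{5/4}.$$

Now $|T_l-T_i|^{5/4}\le(|l-i|\,\|g\|_\infty)^{1/4}\sum_n|g_n|$, where $n$ runs over the bonds between $i$ and $l$. Hence

$$|g_i-Jm_i(T_i)|\le C_B\,\epsilon\sum_le^{-c|i-l|}|g_l|.\tag{6.3}$$

Suppose (6.3) holds for all $i$ in an interval $I$. Let $P=\sum_{i\in I}\max(-g_i,0)$ be the total rise of $T$ on $I$. Recall that $J\ge0$, and that $m_i>0$ except at no more than $2n_0$ bonds. Therefore

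$$P\le CJ+C_B\epsilon\Big(\sum_{i\in I}|g_i|+M\Big).$$

Also $\sum_I|g_i|=\sum_Ig_i+2P\le M+2P$. So for $\epsilon$ small, depending on $B$,

$$P\le C_B(J+\epsilon M).\tag{6.4}$$

### Step 3. Upper bound

Suppose that $M\to\infty$ along a sequence of self-consistent profiles. We first show that $\epsilon\to0$.

Rescale by $M$, so that the profile is $\tau=T/M\le1$. By the assumptions on $V$ and $W$,

$$|V_M'(s)-bs|+|W'_M(s)-as|\le\eta_M(1+|s|),\qquad\eta_M\to0 .$$

Let $u_x^\infty$ be the Poisson solution for the harmonic pair and its current, at temperature 1. It is a quadratic polynomial, so each $\partial_{p_y}^2u_x^\infty$ is constant.

Apply the rescaled anharmonic generator to $u_x^\infty$ and integrate against $\mu_\tau$. By (4.2) and Lemma 1, replacing the forces and the current by their harmonic versions costs $O(\eta_M)$. With (5.3) we obtain, uniformly in $i$,

$$(K(\infty)g)_i/M=J/M+O(\eta_M).$$

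Item 2 of Proposition 8 and $J\le\gamma T_+$ now give $\|g\|_\infty=o(M)$.

Let $i_1$ be a maximum point of $T$. Let $i_0$ be minimal such that $T\ge M/2$ on $[i_0,i_1]$. Eventually $T_L<M/2$, so $i_0>1$ and $T_{i_0}\le M/2+o(M)$. The profile thus rises by at least $M/2-o(M)$ on this interval. But (6.4) with $B=2$ bounds the rise by $o(M)$. This contradiction proves that $M\le M_0$ for all self-consistent profiles.

By (6.1) and (6.2), it follows that $J+\sum_i\sigma_i\le C/N$.

### Step 4. The gradient tends to zero

Suppose that $|g_{x_1}|\ge\delta>0$ along a sequence of profiles and sites with $N\to\infty$. Integrate (5.2), with the plus sign, against $\mu_T$ and use (6.1). This gives $\mu_T(\phi_x)\to0$.

At least one site $y\in\{x,x^+\}$ has $T_y\ge\delta$. Pass to a subsequence along which:

- the choice $y=x$ or $y=x^+$ is fixed, and so is the wall adjacent to $y$, if any;
- $T_y\to\vartheta\ge\delta$;
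- the law of $(q_v)_{|v-y|\le1}$ converges weakly to some $\nu$.

Tightness comes from Lemma 1. By (5.1) and (6.1),

$$\nu(\vartheta\,\partial_{q_y}\psi-\psi\,\partial_{q_y}U)=0\qquad\text{for all }\psi\in C_c^\infty .$$

So under $\nu$, the conditional law of $q_y$ has density proportional to $e^{-U/\vartheta}$. This density is positive everywhere, so $\nu(\phi_x)>0$, a contradiction. Hence $\epsilon\to0$ uniformly as $N\to\infty$.

### Step 5. Lower bound

Let $i_0$ be minimal such that $T\ge\theta_0$ on $[i_0,N]$. If $i_0>1$, then $T_{i_0}\le\theta_0+o(1)$, whereas $T_N\ge2\theta_0$. But (6.4) with $B=M_0/\theta_0$ bounds the rise on this interval by $o(1)$. So for large $N$ we have $T\ge\theta_0$ everywhere.

### Step 6. Fourier's law

Now (6.3) holds at every bond. It gives $\|g\|_\infty\le CJ+C\epsilon\|g\|_\infty$, so $\|g\|_\infty\le CJ$. Then $\epsilon=O(N^{-1/4})$, and (6.3) becomes

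$$T_i-T_{i+1}=J\big(m_i(T_i)+O(N^{-1/4})\big).\tag{6.5}$$

In particular $g_i\ge0$ for $\|i\|\ge n_0$. With (6.2), this proves item 1 of the theorem.

Item 3 of Proposition 8 turns (6.5) into the local form of Fourier's law. Summing, and using the uniform continuity of $\kappa$ on $[\theta_0,M_0]$,

$$\int_{T_i}^{T_L}\kappa(\theta)\,d\theta=J\,(i+o(N))\qquad\text{uniformly in }i.$$

The case $i=N$ completes item 2, and general $i$ gives item 3. For item 4, rescale by $T_x$ and apply (4.3) with reference profile 1. Item 1 gives $\omega_x\le C/N$.

### Step 7. Existence

Fix $N$ large and write $J_i(T)=\mu_T(j_x)$ for $x_1=i$. On the box $[\theta_0,2T_+]^{N-2}$ consider the map

$$(T_2,\dots,T_{N-1})\longmapsto\big(J_i(T)-J_{i-1}(T)\big)_{i=2}^{N-1}.$$

Its zeros are the self-consistent profiles. It is jointly continuous in these variables and $T_L$, by Lemma 1 and the uniqueness of $\mu_T$. By item 1, no zero lies on the boundary of the box as $T_L$ is moved to $T_R$.

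When $T_L=T_R$, item 1 shows that the only zero is the constant profile. By Proposition 8, the derivative there is $\nabla^{\mathsf T}K\nabla$, whose quadratic form is positive definite. The Brouwer degree is therefore 1, and a zero exists for every $T_L\in[T_R,T_+]$. ∎

## 7. Proof of Theorem 2

Let $T,T'$ be self-consistent with the same boundary values, and with currents $J\ge J'$. Put $h=T'-T$ and $\lambda=J-J'$. By Theorem 1, both profiles lie in $[\theta_0,2T_+]$ and have gradient $O(1/N)$, and $\|h\|_\infty\to0$.

By Lemma 4, the *nonequilibrium* profile $T$ is mixing. Let $u_x^T$ be its Poisson solution for $j_x$. For $x_1=n$, (4.3) gives

$$-\lambda=\sum_l\tilde A_{nl}h_l,\qquad\tilde A_{nl}=\gamma\sum_{y_1=l}\mu_{T'}(\partial^2_{p_y}u_x^T),\qquad|\tilde A_{nl}|\le Ce^{-c|n-l|}.\tag{7.1}$$

**Claim.** For fixed $R$, $\tilde A_{nl}-A_{nl}(T_i)\to0$ uniformly over $|n-i|\le R$.

Let $u_x^\theta$ be the Poisson solution for the constant profile $\theta=T_i$. Split the time integrals at $t_0$. Using (2.3) and $J=O(1/N)$ before $t_0$, and (4.1) afterwards,

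$$|u_x^T-u_x^\theta|\le C_R\big(e^{Ct_0}N^{-1/2}+e^{-ct_0}\big)G_{x,\alpha'}^{k'}.$$

The right side is $o(1)G_{x,\alpha'}^{k'}$ if $t_0\to\infty$ slowly. Second differences and the bound on third derivatives give the same conclusion for $\partial_{p_y}^2(u_x^T-u_x^\theta)$. By (4.4), we may then replace $\mu_{T'}$ by $\mu_\theta$. The quantity $\mu_\theta(\partial^2_{p_y}u^\theta_x)$ is unchanged by scaling, and the sum over $y$ is dominated by (4.2). This proves the claim.

Multiply (7.1) by $K(T_i)^{-1}$ and use (5.3). For a small $c>0$ and some $\epsilon_N\to0$,

$$|h_{i+1}-h_i-\lambda m_i(T_i)|\le\epsilon_N\hat h_i,\qquad\hat h_i=\max_le^{-c|i-l|}|h_l|.$$

Sum this between $i$ and $l$, using $\hat h_n\le e^{c|n-i|}\hat h_i$. We get $\hat h_i\le|h_i|+C\lambda+C\epsilon_N\hat h_i$, so $\hat h_i\le2|h_i|+C\lambda$ for large $N$. Therefore

$$h_{i+1}=(1+a_i)h_i+\lambda\big(m_i(T_i)+b_i\big),\qquad|a_i|+|b_i|\le C\epsilon_N .$$

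Since $h_1=h_N=0$,

$$0=\lambda\sum_{i=1}^{N-1}\pi_i\big(m_i(T_i)+b_i\big),\qquad\pi_i=\prod_{i<n<N}(1+a_n)>0 .$$

Terms with $\|i\|\ge n_0$ are at least $c\pi_i$, and the others are at least $-C\pi_i$. Since $\pi_i/\pi_{i+1}\to1$ uniformly, the at most $n_0$ exceptional terms at each wall are outweighed by a fixed number of adjacent terms. So the sum is positive for large $N$. Hence $\lambda=0$, and the recursion gives $h\equiv0$. ∎
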